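\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[margin=2.4cm]{geometry}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\db}{\overline\partial}
\newcommand{\cC}{\mathscr C}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{que}[thm]{Question}
\numberwithin{equation}{section}

\begin{document}
\title[Closed range in the critical signature]{On the closed range of the Kohn Laplacian in the critical signature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a compact CR manifold with non-degenerate Levi form of signature $(q,q+1)$. Boutet de Monvel asked when its Kohn Laplacian has closed range. We show that it does if $q\geq1$ and $X$ embeds, in any codimension, into a compact K\"ahler manifold. For real hypersurfaces of arbitrary compact complex manifolds we give a cohomological sufficient condition. It implies that a strictly pseudoconvex CR three-manifold is embeddable if and only if it is a hypersurface of a compact complex surface, and that a transversal CR vector field forces closed range for every $q$. In all these cases the Szeg\H{o} projections are Fourier integral operators.
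\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statement of the main results}

Let $(X,T^{1,0}X)$ be a compact connected orientable CR manifold of hypersurface type and dimension $2n-1$, $n\geq2$, whose Levi form is non-degenerate of signature $(n_-,n_+)$. We write $\Box^{(j)}_b$ for the Kohn Laplacian on $(0,j)$-forms and $\Pi^{(j)}$ for the Szeg\H{o} projection onto its kernel. We say that $X$ \emph{has closed range} if every $\Box_b^{(j)}$ has closed range in $L^2$. This is the hypothesis under which Boutet de Monvel--Sj\"ostrand \cite{BS76} and Hsiao \cite{Hs10} describe the singularities of $\Pi^{(j)}$.

By Kohn's estimates, $X$ has closed range whenever $|n_--n_+|\neq1$. What remains is the \emph{critical signature} $(q,q+1)$, where $n=2q+2$. For $q=0$ the work of Boutet de Monvel \cite{BdM75}, Harvey--Lawson \cite{HL75}, Burns \cite{Bu79} and Kohn \cite{Ko85,Ko86} shows that three properties are equivalent: embeddability in some $\C^N$, the existence of a complex filling, and closed range. All three can fail. For general $q$, Hsiao and Marinescu record the following question of Boutet de Monvel \cite[Question 1.1]{HM}.

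\begin{que}\label{q}
Which compact CR manifolds of signature $(q,q+1)$ have closed range?
\end{que}

They prove that a transversal CR $S^1$ action is sufficient \cite[Theorem 1.12]{HM}, which covers the hyperquadrics in $\C\mathbb P^n$. The closed range theorems for submanifolds of Shaw \cite{Sh85}, Baracco \cite{Ba12} and Baracco--Tumanov \cite{BT20} concern pseudoconvex CR manifolds.

A compact CR manifold with indefinite Levi form never embeds into $\C^N$. The natural ambient spaces are projective or, more generally, compact K\"ahler manifolds. Our first result says that with this change, embeddability still implies fillability and closed range.

\begin{thm}\label{t-kahler}
Assume that the Levi form of $X$ is indefinite and that $X$ admits a CR embedding into a compact K\"ahler manifold $Z$ of any dimension. Then:
\begin{enumerate}
\item[(i)] $X$ is CR isomorphic to a real hypersurface which divides a compact K\"ahler manifold $Z'$ of dimension $n$ into two domains. If $Z$ is projective, so is $Z'$.
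\item[(ii)] $X$ has closed range.
\end{enumerate}
\end{thm}

Next let $X$ be a real hypersurface of a compact connected complex manifold $Z$, not necessarily K\"ahler. It may happen that $Z\setminus X$ is connected, as for a sphere in a Hopf surface, and then $Z$ provides no filling. In that case we fix a smooth map $t:Z\to\R/\Z$ having $0$ as a regular value, with $t^{-1}(0)=X$. For $z\in\C$ let $L_z$ be the trivial smooth line bundle with the holomorphic structure
\begin{equation}\label{e-Lz}
\db_z:=\db+z\,\db t\wedge .
\end{equation}

\begin{thm}\label{t-hyp}
Let $X$ be a real hypersurface of signature $(q,q+1)$, $q\geq0$, in a compact connected complex manifold $Z$. Then $X$ has closed range in each of the following cases:
\begin{enumerate}
\item[(i)] $Z\setminus X$ is disconnected;
\item[(ii)] $Z\setminus X$ is connected and $H^{q+1}(Z,L_z)=0$ for at least one $z\in\C$.
\end{enumerate}
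\end{thm}

Case (i) belongs to the classical theory of the $\db$-Neumann problem, cf.\ \cite{FK72,Sh85}, and comes out of the same proof as (ii). On a surface the vanishing in (ii) is automatic. This adds a fourth property to the list above.

\begin{thm}\label{t-surf}
A compact connected strictly pseudoconvex CR three-manifold is embeddable in some $\C^N$ if and only if it is CR isomorphic to a real hypersurface of a compact complex surface.
\end{thm}

The ``only if'' part is due to Lempert \cite{Le95}. Kato \cite{Ka79} studied surfaces containing a non-separating strictly pseudoconvex hypersurface which bounds a Stein space. Theorem \ref{t-surf} shows that the last requirement is always met. Our proof does not use the global spherical shell conjecture, a solution of which is announced in \cite{OAI}.

A real vector field $T$ on $X$ is called \emph{CR} if its flow preserves $T^{1,0}X$. It is called \emph{transversal} if it is nowhere tangent to $\operatorname{Re}T^{1,0}X$.

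\begin{thm}\label{t-flow}
If $X$ carries a transversal CR vector field, then $X$ has closed range.
\end{thm}

For non-degenerate Levi forms this extends \cite[Theorem 1.12]{HM}. The proof given there rests on Fourier series along the orbits and on an invariant Hermitian metric. We assume neither that the orbits are closed nor that such a metric exists.

Closed range gives a spectral gap at $0$, so \cite[Theorem 4.1]{HM} yields the following.

\begin{cor}\label{c}
Let $X$ have signature $(q,q+1)$ and satisfy the hypotheses of Theorem \ref{t-kahler}, \ref{t-hyp} or \ref{t-flow}, or be a hypersurface of a compact complex surface. Then locally, modulo smooth kernels,
\[
\Pi^{(q)}(x,y)\equiv\int_0^\infty e^{i\varphi_-(x,y)\tau}s_-(x,y,\tau)\,d\tau,\qquad
\Pi^{(q+1)}(x,y)\equiv\int_0^\infty e^{i\varphi_+(x,y)\tau}s_+(x,y,\tau)\,d\tau,
\]
with the phases $\varphi_\pm$ and the classical symbols $s_\pm$ of order $n-1$ of \cite[Theorem 4.1]{HM}.
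\end{cor}

These results answer Question \ref{q} only in part. For $q\geq1$ our conditions are sufficient, and we do not characterize closed range among all abstract CR manifolds. We also do not know whether the vanishing hypothesis in Theorem \ref{t-hyp}(ii) can be dropped when $q\geq1$.

Several ideas used below come from elsewhere. The use of a jump formula to prove closed range goes back to Shaw \cite{Sh85}. The treatment of periodic ends follows Taubes \cite{Ta87}. For projective $Z$, the fact that $X$ lies in a subvariety of dimension $n$ is the CR Chow theorem of Hill--Nacinovich \cite{HN04}, in the line of Andreotti \cite{An63}. For K\"ahler $Z$ we replace sections of line bundles by quasi-plurisubharmonic functions with large Lelong numbers. This method is due to Ou \cite{Ou25}, see also \cite{CP25}, and rests on Demailly's mass concentration \cite{De93}.

The paper is organized as follows. Section \ref{s-prel} fixes notation and draws from \cite{HM} a singular sequence which exists whenever closed range fails. In Section \ref{s-ext} we extend this sequence to one side of $X$ and obtain a criterion for closed range in terms of possibly non-compact fillings. Section \ref{s-hyp} contains the proofs of Theorems \ref{t-hyp}, \ref{t-surf} and \ref{t-flow}. Theorem \ref{t-kahler} is proved in Section \ref{s-kahler}.

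\section{Preliminaries}\label{s-prel}

\subsection{Notations and terminology}
We denote by $\Omega^{0,j}$ the smooth $(0,j)$-forms and by $\Omega^{0,j}_0$ those with compact support. We fix a Hermitian metric on $\C TX$ as in \cite{HM}. Whether $\db_b$ has closed range does not depend on this choice.

Let $\omega_0$ be a nowhere vanishing real $1$-form annihilating $T^{1,0}X$. The Levi form is $\mathcal L(U,\ol V)=\frac1{2i}\langle[U,\ol V],\omega_0\rangle$. It has $n_-$ negative and $n_+$ positive eigenvalues. We put
\[
\Sigma^\pm=\{(x,\pm\tau\omega_0(x));\ \tau>0\}\subset T^*X .
\]
If $X=\{r=0\}$ is a hypersurface of a complex manifold, with $dr\neq0$ on $X$, we take for $\omega_0$ a positive multiple of the restriction of
\[
\theta:=i(\partial r-\db r).
\]
Then $\mathcal L$ is a positive multiple of $\partial\db r$ on $T^{1,0}X$. In the critical case we choose the sign of $r$ so that $(n_-,n_+)=(q,q+1)$, and we call $\{r<0\}$ the \emph{inner side} of $X$.

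We use the following standard fact. If $dr(x)\neq0$ and $\xi\neq0$ is a $(1,0)$-vector at $x$ with $\partial r(\xi)=0$, there is a holomorphic disc $\gamma$ with $\gamma(0)=x$, $\gamma'(0)=\xi$ and
\begin{equation}\label{e-disc}
r(\gamma(\zeta))=r(x)+\partial\db r(\xi,\ol\xi)\,|\zeta|^2+O(|\zeta|^3).
\end{equation}

Condition $Y(j)$ holds on $X$ for $j\notin\{n_-,n_+\}$. Hence $\db_b:L^2_{(0,j)}\to L^2_{(0,j+1)}$ has closed range unless $\{j,j+1\}=\{n_-,n_+\}$, see \cite{FK72}. So in the critical case $X$ has closed range if and only if
\begin{equation}\label{e-crit}
\db_b:L^2_{(0,q)}(X)\to L^2_{(0,q+1)}(X)
\end{equation}
has closed range.

\subsection{Forms of low energy}
Let $\Pi^{(j)}_{\leq1}$ be the spectral projection of $\Box^{(j)}_b$ for the interval $[0,1]$. We need the following consequence of \cite[Theorems 1.7 and 4.1]{HM}.

\begin{thm}[Hsiao--Marinescu]\label{t-HM}
Let $X$ have signature $(q,q+1)$.
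\begin{enumerate}
\item[(a)] The spectrum of $\Box_b^{(q)}$ is discrete in $]0,\infty[$, and the eigenforms with positive eigenvalue are smooth.
\item[(b)] $\Pi^{(q)}_{\leq1}$ and $\Pi^{(q+1)}_{\leq1}$ are pseudodifferential operators of order $0$ and type $(\frac12,\frac12)$. The first is smoothing microlocally outside $\Sigma^-$, and the second outside $\Sigma^+$.
\end{enumerate}
\end{thm}

The last assertion follows from the form of the kernels. Indeed, the phases $\varphi_\mp$ vanish only on the diagonal, where $d_x\varphi_\mp=\mp\omega_0$.

\begin{lem}\label{l-seq}
Let $X$ have signature $(q,q+1)$ and suppose that $X$ does not have closed range. Then there is an orthonormal sequence $u_k\in\Omega^{0,q}(X)$ such that:
\begin{enumerate}
\item[(a)] $u_k\perp\operatorname{Ker}\db_b$;
\item[(b)] $\db_bu_k\to0$ in $\cC^\infty$;
\item[(c)] $\norm{Au_k}\to0$ for every classical pseudodifferential operator $A$ of order $0$ whose principal symbol vanishes on $\Sigma^-$.
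\end{enumerate}
\end{lem}

\begin{proof}
The subspace $(\operatorname{Ker}\db_b)^\perp$ reduces $\Box_b^{(q)}$, and $\Box_b^{(q)}$ is injective on it. Since \eqref{e-crit} does not have closed range, the spectrum of the restriction accumulates at $0$. By Theorem \ref{t-HM}(a), this subspace contains smooth orthonormal eigenforms $u_k$ with eigenvalues in $]0,1]$. This gives (a). As $u_k\to0$ weakly, every smoothing operator sends $u_k$ to a sequence tending to $0$ in $\cC^\infty$.

The form $\db_bu_k$ is an eigenform of $\Box_b^{(q+1)}$ with the same eigenvalue. Hence
\[
\db_bu_k=\Pi^{(q+1)}_{\leq1}\,\db_b\,\Pi^{(q)}_{\leq1}u_k .
\]
The operator on the right is smoothing, by Theorem \ref{t-HM}(b) and because $\Sigma^+\cap\Sigma^-=\emptyset$. This proves (b).

For (c), fix $\varepsilon>0$. Choose a classical operator $Q$ of order $0$ which equals the identity microlocally near $\Sigma^-$, and such that the principal symbol of $AQ$ has norm at most $\varepsilon$. Then $(I-Q)\Pi^{(q)}_{\leq1}$ is smoothing, so $A(I-Q)u_k\to0$. Moreover $AQ$ is the sum of a compact operator and an operator of norm at most $2\varepsilon$. Thus $\limsup\norm{Au_k}\leq2\varepsilon$.
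\end{proof}

\section{Extension of low energy forms and a closed range criterion}\label{s-ext}

In this section $X$ has signature $(q,q+1)$ and is a real hypersurface of a complex manifold $Y$, which need not be compact. We assume that $X$ is the boundary of an open set $M\subset Y$ which coincides near $X$ with the inner side $\{r<0\}$. For $g\in\Omega^{0,j}(\ol M)$ let $g_b\in\Omega^{0,j}(X)$ be the restriction of $g$ to $\Lambda^jT^{0,1}X$. Then $(\db g)_b=\db_bg_b$.

\begin{lem}\label{l-ext}
Let $(u_k)$ be as in Lemma \ref{l-seq}. There are $g_k\in\Omega^{0,q}(\ol M)$, supported in a fixed compact subset of $\ol M$, such that
\[
\db g_k\to0\ \text{ in }\cC^\infty(\ol M),\qquad \norm{(g_k)_b-u_k}\to0 .
\]
\end{lem}

\begin{proof}
For $u\in\Omega^{0,j}(X)$ choose a form $\wt u$ on $Y$ with $\wt u_b=u$. Consider the current
\[
\iota u:=\db 1_M\wedge\wt u=-\delta(r)\,\db r\wedge\wt u .
\]
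It does not depend on $\wt u$, and $\db\iota u=-\iota\db_bu$.

Fix a Hermitian metric on $Y$. Let $G$ be a properly supported classical parametrix of the elliptic operator $\db\,\db^*+\db^*\db$, acting in all degrees. Since $G$ commutes with $\db$ modulo smoothing operators,
\[
\db\,\db^*G=I-\db^*G\,\db+R
\]
with $R$ smoothing and properly supported. Put $Pu:=(\db^*G\,\iota u)|_M$. As $\iota u$ vanishes in $M$, we get
\begin{equation}\label{e-P}
\db Pu=P\db_bu+(R\,\iota u)|_M .
\end{equation}

The terms of the symbol of $\db^*G$ are rational in the fibre variable, so this operator has the transmission property. We recall two consequences, see \cite{BdM71} and \cite[\S18.2]{Ho85}. First, $P$ is continuous from $\cC^\infty(X)$ to $\cC^\infty(\ol M)$. Second, $Bu:=(Pu)_b$ is a classical pseudodifferential operator of order $0$ on $X$. Its principal symbol is obtained from that of $\db^*G$ by inverse Fourier transformation in the conormal variable, followed by the limit $r\to0^-$.

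We compute this symbol on $\Sigma^-$. The covectors of $Y$ above a point of $\Sigma^-$ are $\zeta=-\tau\theta+s\,dr$, with $\tau>0$ fixed and $s\in\R$. Since $\theta^{0,1}=-i\,\db r$, we have $\zeta^{0,1}=(s+i\tau)\db r$. The symbol of $\db$ at $\zeta$ is therefore $i(s+i\tau)\,\db r\wedge$. That of $\db^*G$ is
\[
\frac{1}{i(s+i\tau)}\cdot\frac{(\db r\wedge)^*}{|\db r|^2}.
\]
Applied to $-\db r\wedge\wt u$, it gives a form with tangential part $-u/(i(s+i\tau))$. For $r<0$ the residue theorem gives
\[
\frac1{2\pi}\int_\R\frac{-e^{irs}}{i(s+i\tau)}\,ds=e^{\tau r}.
\]
So the principal symbol of $B$ is the identity on $\Sigma^-$.

Set $g_k=Pu_k$. By Lemma \ref{l-seq}(c), applied to $A=B-I$, we have $\norm{(g_k)_b-u_k}\to0$. By \eqref{e-P}, Lemma \ref{l-seq}(b) and the weak convergence $u_k\to0$, we have $\db g_k\to0$ in $\cC^\infty(\ol M)$. The supports lie in a fixed compact set because $G$ is properly supported.
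\end{proof}

\begin{thm}\label{t-crit}
Let $Y$ carry a complete Hermitian metric and a smooth weight $e^{-\phi}$, and use them to define $L^2$ norms and $\db^*$. Assume that there are a compact set $K\subset\ol M$ containing $X$ and a constant $C$ such that
\begin{equation}\label{e-fund}
\norm\alpha^2\leq C\big(\norm{\db\alpha}^2+\norm{\db^*\alpha}^2\big)\qquad\text{for all }\alpha\in\Omega_0^{0,q+1}(M\setminus K).
\end{equation}
Then $X$ has closed range.
\end{thm}

\begin{proof}
We first construct the $\db$-Neumann operator of $M$ in degree $q+1$. Write $\mathcal Q(\alpha)=\norm{\db\alpha}^2+\norm{\db^*\alpha}^2$ for $(0,q+1)$-forms $\alpha$ on $M$ in $\operatorname{Dom}\db\cap\operatorname{Dom}\db^*$. Take $\chi\in\cC_0^\infty(Y)$ equal to $1$ near $K$. By completeness, $(1-\chi)\alpha$ is a limit in the graph norm of forms in $\Omega_0^{0,q+1}(M\setminus K)$. So \eqref{e-fund} gives
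\begin{equation}\label{e-fund2}
\norm\alpha^2\leq C'\Big(\mathcal Q(\alpha)+\norm{\alpha}^2_{L^2(M\cap\operatorname{supp}\chi)}\Big).
\end{equation}

The Levi form of $M$ has $q+1=n-(q+1)$ positive eigenvalues, which is condition $Z(q+1)$. Hence the subelliptic $\frac12$-estimate holds in degree $q+1$ on compact subsets of $\ol M$ \cite{FK72,Ho65}. By \eqref{e-fund2} and Rellich's lemma, every bounded sequence with $\mathcal Q(\alpha_k)\to0$ has a subsequence converging in $L^2$. Thus the harmonic space $\{\mathcal Q=0\}$ is finite dimensional, and $\norm\alpha^2\leq C''\mathcal Q(\alpha)$ on its orthogonal complement. So the $\db$-Neumann operator $N$ exists and is bounded in degree $q+1$.

Kohn's regularity theorem is local \cite{FK72}. If $w\in L^2$ is smooth on $\ol M$, then so is $Nw$, and
\begin{equation}\label{e-reg}
\norm{\chi Nw}_{s+1}\leq C_s\big(\norm{\chi_1w}_s+\norm w\big),\qquad s\geq0,
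\end{equation}
where $\chi_1\in\cC_0^\infty(Y)$ equals $1$ near $\operatorname{supp}\chi$.

Suppose now that $X$ does not have closed range. Take $u_k$ and $g_k$ from Lemmas \ref{l-seq} and \ref{l-ext}, and put $v_k=\db^*N\db g_k$. The form $\db g_k$ lies in the range of $\db$, so $\db v_k=\db g_k$. By \eqref{e-reg} and the trace theorem, $\norm{(v_k)_b}\to0$. Hence the forms $h_k=(g_k-v_k)_b$ are smooth and $\db_b$-closed, and $\norm{h_k-u_k}\to0$. But $u_k\perp h_k$ and $\norm{u_k}=1$, so $\norm{h_k-u_k}\geq1$. This is a contradiction.
\end{proof}

\section{Real hypersurfaces of compact complex manifolds}\label{s-hyp}

Let $X$ be a real hypersurface of a compact connected complex manifold $Z$. It is two-sided because it is orientable.

\subsection{The infinite cyclic covering}\label{s-cov}
Assume that $Z\setminus X$ is connected, and let $t:Z\to\R/\Z$ be as in the introduction. The map $t$ defines a connected infinite cyclic covering $\wt Z\to Z$. On $\wt Z$ it lifts to a proper real function, again written $t$. We have $t\circ\sigma=t+1$ for a generator $\sigma$ of the deck group, and $\{t=0\}\subset\wt Z$ is a copy of $X$.

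Replacing $t$ by $-t$ exchanges $L_z$ and $L_{-z}$. We may therefore assume that $\partial\db t$ has a positive eigenvalue on $T^{1,0}X$. In the critical case we assume that $\{t<0\}$ is the inner side.

The bundles $L_z$ form a holomorphic line bundle on $Z\times\C$. By Grauert's semicontinuity theorem, for each $j$,
\begin{equation}\label{e-jump}
\{z\in\C;\ H^j(Z,L_z)\neq0\}\ \text{ is discrete or equal to }\C .
\end{equation}
We have $L_z\otimes L_{z'}=L_{z+z'}$. The constant metric on $L_z$ has curvature form $2(\operatorname{Re}z)\,i\partial\db t$, since $e^{-zt}$ is a local holomorphic frame.

\begin{proof}[Proof of Theorem \ref{t-hyp}]
In case (i) we apply Theorem \ref{t-crit} with $Y=Z$, with $M$ the component of $Z\setminus X$ on the inner side, and with $K=\ol M$.

In case (ii), by \eqref{e-jump} there is $a\in\R$ such that $H^{q+1}(Z,L_{a+is})=0$ for all $s\in[0,2\pi]$. Fix a Hermitian metric on $Z$. In degree $q+1$, the lowest eigenvalue of $\db_z\db_z^*+\db_z^*\db_z$ depends continuously on $z$. By Hodge theory it is positive on this segment. So there is $C$ with
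\begin{equation}\label{e-gap}
\norm\beta^2\leq C\big(\norm{\db_{a+is}\beta}^2+\norm{\db_{a+is}^*\beta}^2\big),\qquad\beta\in\Omega^{0,q+1}(Z),\ s\in[0,2\pi].
\end{equation}

Give $\wt Z$ the pull-back metric, which is complete. For a compactly supported form $\alpha$ on $\wt Z$ put
\[
\widehat\alpha_s=\sum_{m\in\Z}(\sigma^m)^*\big(e^{-ist}\alpha\big).
\]
This is a form on $Z$, and Parseval's formula gives
\[
\norm\alpha^2=\frac1{2\pi}\int_0^{2\pi}\norm{\widehat\alpha_s}^2ds .
\]
The transform takes $\db_a\alpha$ to $\db_{a+is}\widehat\alpha_s$ and $\db_a^*\alpha$ to $\db_{a+is}^*\widehat\alpha_s$. Integrating \eqref{e-gap} over $s$, we obtain
\[
\norm\alpha^2\leq C\big(\norm{\db_a\alpha}^2+\norm{\db_a^*\alpha}^2\big),\qquad\alpha\in\Omega^{0,q+1}_0(\wt Z).
\]
Since $\db_a=e^{-at}\,\db\,e^{at}$, this is \eqref{e-fund} for the weight $e^{-2at}$. Theorem \ref{t-crit} applies with $Y=\wt Z$ and $M=\{t<0\}$.
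\end{proof}

\begin{lem}\label{l-ph}
If $Z\setminus X$ is connected, there is no $f\in\cC^\infty(Z,\R)$ such that $t+f$ is pluriharmonic on $\wt Z$. In particular, if $Z$ is K\"ahler, then $Z\setminus X$ is disconnected.
\end{lem}

\begin{proof}
Suppose that $u=t+f$ is pluriharmonic. As $t$ is proper and $f$ is bounded, $u$ attains its minimum over $\{t\geq0\}$ at some point $x$.

If $t(x)=0$, then by \eqref{e-disc} there is a disc $\gamma$ centred at $x$ with $t\circ\gamma>0$ away from the centre. The harmonic function $u\circ\gamma$ has a minimum at $0$, so it is constant. Thus in any case the minimum is attained at a point where $t>0$. Then $u$ is constant near that point, and hence on $\wt Z$. This contradicts $u\circ\sigma=u+1$.

If $Z$ is K\"ahler, the closed form $dt$ is cohomologous to the real part of a closed holomorphic $1$-form, which provides such an $f$.
\end{proof}

\subsection{Surfaces}

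\begin{proof}[Proof of Theorem \ref{t-surf}]
If $X$ is embeddable, it bounds a domain in a projective surface by \cite{Le95}. Conversely, let $X\subset Z$ with $\dim Z=2$. Closed range implies embeddability \cite{BdM75,Ko85}. So by Theorem \ref{t-hyp} it suffices to find $z$ with $H^1(Z,L_z)=0$ when $Z\setminus X$ is connected.

By Lemma \ref{l-ph}, $Z$ is not K\"ahler. Surfaces with $\chi(\mathcal O_Z)<0$ are birationally ruled, hence projective \cite{BHPV}. So $\chi(\mathcal O_Z)\geq0$. The Riemann--Roch theorem gives $\chi(L_z)=\chi(\mathcal O_Z)$, and therefore
\begin{equation}\label{e-h1}
h^1(Z,L_z)\leq h^0(Z,L_z)+h^2(Z,L_z).
\end{equation}

Let $\omega$ be a Gauduchon metric on $Z$, so that $\partial\db\omega=0$ \cite{Ga77}. Put $\kappa=\int_Zi\partial\db t\wedge\omega$. We claim that $\kappa\neq0$.

The elliptic operator $f\mapsto i\partial\db f\wedge\omega$ has index $0$, and its kernel consists of the constants. Its range is therefore the space of $4$-forms with integral $0$. If $\kappa=0$, we thus find $f$ such that the real $(1,1)$-form $\beta=i\partial\db(t+f)$ is primitive. A primitive $(1,1)$-form on a surface is anti-self-dual. Moreover $\beta=d\big(i\db(t+f)\big)$ is exact on $Z$. Hence $\norm\beta^2=-\int_Z\beta^2=0$, contrary to Lemma \ref{l-ph}. This proves the claim.

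The degree of $L_z$ with respect to $\omega$ is $\kappa\operatorname{Re}z/\pi$, so it takes all real values. A line bundle of negative degree has no non-zero section. Thus $H^0(Z,L_z)=0$ for some $z$, and
\[
H^2(Z,L_{z'})\cong H^0(Z,K_Z\otimes L_{-z'})^*=0
\]
for some $z'$. By \eqref{e-jump}, both groups vanish outside a discrete set of parameters. We conclude by \eqref{e-h1}.
\end{proof}

\subsection{Transversal CR vector fields}

\begin{proof}[Proof of Theorem \ref{t-flow}]
We may assume that the signature is $(q,q+1)$. Let $T$ be the vector field, and let $Z=X\times\R/\Z$, with coordinate $t$ on the second factor. Put
\[
T^{0,1}Z=T^{0,1}X\oplus\C\,(T+i\partial_t).
\]
This is an almost complex structure because $T$ is transversal, and it is integrable because $T$ is CR. Every level set of $t$ is CR isomorphic to $X$. With the sign convention of Section \ref{s-cov}, the curvature of $L_1$ has at least $q+1$ positive eigenvalues at every point of $Z$.

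Recall the theorem of Andreotti--Grauert \cite{AG62}. If a line bundle $L$ on a compact $n$-dimensional manifold has curvature with at least $n-k$ positive eigenvalues everywhere, then $H^j(L^p\otimes F)=0$ for $j>k$, for any holomorphic vector bundle $F$ and all large $p$.

We apply this with $k=q+1$. Taking $F=\mathcal O_Z$ gives $H^j(Z,L_p)=0$ for $j>q+1$. Taking $F=K_Z$ and using Serre duality gives $H^j(Z,L_{-p})=0$ for $j<q+1$. By \eqref{e-jump} there is a $z$ such that $H^j(Z,L_z)=0$ for all $j\neq q+1$. For this $z$,
\[
h^{q+1}(Z,L_z)=|\chi(L_z)|=\Big|\int_Z\operatorname{Td}(Z)\Big|.
\]
As a smooth complex vector bundle, $T^{1,0}Z$ is pulled back from $X$. Since $\dim_\R X<2n$, the integral vanishes. Theorem \ref{t-hyp}(ii) now applies to $X\times\{0\}\subset Z$.
\end{proof}

\section{CR submanifolds of compact K\"ahler manifolds}\label{s-kahler}

Let $X$ have indefinite Levi form and be CR embedded in a compact K\"ahler manifold $(Z,\omega)$. We write $dd^c=\frac i\pi\partial\db$. A function $\Phi$ is \emph{$\omega$-psh} if it is quasi-plurisubharmonic, not identically $-\infty$, and $\omega+dd^c\Phi\geq0$. Its Lelong number $\nu(\Phi,p)$ is the supremum of all $\lambda$ such that $\Phi\leq\lambda\log|x|+O(1)$ in coordinates $x$ centred at $p$.

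\subsection{The complex collar}
Near any point, a suitable coordinate projection maps $X$ CR isomorphically onto a real hypersurface of $\C^n$. The remaining coordinates are CR functions on this hypersurface. Since the Levi form is indefinite, Lewy's theorem extends them holomorphically to a full neighbourhood. Their graph is a germ of $n$-dimensional complex submanifold of $Z$ containing $X$.

This germ is unique, because a real hypersurface is a set of uniqueness for holomorphic functions. The germs therefore glue to a locally closed complex submanifold $U\subset Z$ of dimension $n$ containing $X$. After shrinking, $U$ is a connected tubular neighbourhood $\{|r|<3\delta\}$ of $X=\{r=0\}$, and all level sets of $r$ are compact, smooth and have indefinite Levi form. Put $U_s=\{|r|<s\}$.

\begin{lem}\label{l-bound}
For each $p\in U_{2\delta}$ there is a constant $C$ such that $\nu(\Phi,p)\leq C$ for every $\omega|_U$-psh function $\Phi$ on $U$.
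\end{lem}

\begin{proof}
By compactness there is $c>0$ with the following property. At each point $x$ with $\delta\leq|r(x)|\leq2\delta$ there is a unit $(1,0)$-vector $\xi$ with $\partial r(\xi)=0$ and $r(x)\,\partial\db r(\xi,\ol\xi)\leq-c$. Let $\gamma$ be the corresponding disc \eqref{e-disc}. Near its centre it stays in $\ol U_{2\delta}$.

If $A$ is large, depending only on $c$, then $dd^c(-Ar^2)>\omega$ along $\gamma$ near the centre. So $(\Phi-Ar^2)\circ\gamma$ is strictly subharmonic or identically $-\infty$, and it cannot have a finite local maximum at $0$. The maximum of $\Phi-Ar^2$ over $\ol U_{2\delta}$ is therefore attained in $U_\delta$. Consequently
\[
\sup_{U_{2\delta}}\Phi\leq\max_{\ol U_\delta}\Phi+4A\delta^2 .
\]

Normalize $\Phi$ by $\max_{\ol U_\delta}\Phi=0$. The normalized functions are uniformly bounded above on the connected manifold $U_{2\delta}$, and no sequence of them tends to $-\infty$ locally uniformly. By the compactness theorem for plurisubharmonic functions, they form a relatively compact subset of $L^1_{\rm loc}(U_{2\delta})$. This bounds the masses of $\omega+dd^c\Phi$ near $p$, and hence the Lelong numbers.
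\end{proof}

\subsection{Functions with large Lelong numbers}
The next lemma is a version of Ou's construction \cite{Ou25}. We include the proof.

\begin{lem}\label{l-mass}
Let $(W,\eta)$ be a compact connected K\"ahler manifold of dimension $N>n$. Let $(x,y)\in\C^n\times\C^{N-n}$ be coordinates centred at a point $p$. For every $\lambda>0$ there is a $2\eta$-psh function $\varphi$ such that $\{\varphi=-\infty\}$ is a proper analytic subset of $W$ and
\[
\varphi(x,0)\leq\lambda\log|x|+O(1).
\]
\end{lem}

\begin{proof}
For an integer $\ell\geq1$ put $\varepsilon=2\lambda/\ell$. On a small coordinate ball $B$ around $p$, consider
\[
\psi=\frac\varepsilon2\log\Big(\sum_{j=1}^n|x_j|^{2\ell}+|y|^2\Big).
\]
Then $(dd^c\psi)^N$ is the point mass at $p$ of size $\mu=\varepsilon^N\ell^n=(2\lambda)^N\ell^{\,n-N}$. Since $N>n$, we can fix $\ell$ so that $\mu<\int_W\eta^N$.

Let $\vartheta$ be a smooth convex function on $\R$ which is constant on $]-\infty,-1]$ and equals the identity on $[1,\infty[$. Put $\psi_k=\vartheta(\psi+k)-k$. For large $k$, the form $(dd^c\psi_k)^N$ is smooth and non-negative, with compact support in $B$ and total mass $\mu$. By Yau's theorem \cite{Ya78} there is a smooth $\eta$-psh function $\varphi_k$ with $\sup\varphi_k=0$ and
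\[
(\eta+dd^c\varphi_k)^N=(dd^c\psi_k)^N+\Big(1-\frac{\mu}{\int_W\eta^N}\Big)\eta^N .
\]
Write $\eta=dd^c\rho$ near $\ol B$. On $\partial B$ we have $\rho+\varphi_k\leq\psi_k+C$, with $C$ independent of $k$. The comparison principle gives the same inequality on $B$. A subsequence of $(\varphi_k)$ converges in $L^1$ to an $\eta$-psh function $\varphi_\infty$, and $\varphi_\infty\leq\psi+O(1)$ near $p$.

We now use Demailly's regularization theorem \cite{De92}, in the form recalled in \cite[Section 2]{Ou25}. For arbitrarily large $m$, there are a $2\eta$-psh function $\varphi$ and a non-zero coherent ideal $\mathcal J$ such that:
\begin{itemize}
\item $\varphi=\frac1{2m}\log\sum|f_i|^2+O(1)$ for local generators $f_i$ of $\mathcal J$;
\item $|f_i|^2e^{-2m\varphi_\infty}$ is locally integrable.
\end{itemize}
In particular $|f_i|^2e^{-2m\psi}$ is integrable near $p$. The weight $\psi$ is invariant under the coordinate torus, so the same is true for each monomial in the Taylor series of $f_i$. For a monomial $x^\alpha$ not involving $y$, integrability means that
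\[
\frac{|\alpha|+n}{\ell}+N-n>m\varepsilon .
\]
So $f_i(x,0)$ vanishes at $0$ to order at least $2m\lambda-n-\ell(N-n)$. This is at least $m\lambda$ when $m$ is large, and the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{t-kahler}}
Let $V$ be the smallest analytic subset of $Z$ containing $U$. It is irreducible, since $U$ is a connected manifold. We claim that $\dim V=n$.

Suppose that $N:=\dim V>n$. Let $\pi:W\to V$ be a resolution of singularities by blow-ups, which is an isomorphism over $V\setminus V_{\rm sing}$. There are a K\"ahler form $\eta$ on $W$ and a quasi-plurisubharmonic function $\psi_0$, smooth outside $\pi^{-1}(V_{\rm sing})$, such that
\[
\pi^*\omega+dd^c\psi_0\geq2\eta .
\]
Indeed, one takes for $\psi_0$ a small multiple of $\log|s_E|$, where $E$ is an effective exceptional divisor with $-E$ relatively ample. If $V$ is smooth, one takes $\psi_0=0$.

By the minimality of $V$, the set $U\cap V_{\rm sing}$ is a proper analytic subset of $U$. Fix $p\in U_{2\delta}\setminus V_{\rm sing}$. Choose coordinates $(x,y)$ on $W$ centred at $\pi^{-1}(p)$ in which $U=\{y=0\}$.

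Given $\lambda>0$, let $\varphi$ be as in Lemma \ref{l-mass}. On $U\setminus V_{\rm sing}$ put
\[
\Phi=(\varphi+\psi_0)\circ\pi^{-1}.
\]
The image of $\{\varphi=-\infty\}$ under $\pi$ is a proper analytic subset of $V$, so it does not contain $U$. Hence $\Phi\not\equiv-\infty$. The function $\Phi$ is $\omega|_U$-psh and bounded above, so it extends to an $\omega|_U$-psh function on all of $U$. It satisfies $\nu(\Phi,p)\geq\lambda$. For large $\lambda$ this contradicts Lemma \ref{l-bound}, which proves the claim.

Since $U\not\subset V_{\rm sing}$, the inclusion $U\to V$ lifts to the normalization $V^\nu$ of $V$. The lift is an injective holomorphic map between normal spaces of the same dimension. It is therefore an isomorphism onto an open subset, which lies in the regular locus of $V^\nu$.

Let $Z'\to V^\nu$ be a resolution by blow-ups which is an isomorphism over the regular locus. The morphism $Z'\to Z$ is projective. So $Z'$ is a compact K\"ahler manifold, and it is projective if $Z$ is. It contains $U$ as an open subset, and hence $X$ as a real hypersurface. By Lemma \ref{l-ph}, $X$ divides $Z'$ into two domains. This proves (i).

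If $|n_--n_+|\neq1$, assertion (ii) follows from Kohn's estimates. In the critical signature it follows from (i) and Theorem \ref{t-hyp}(i). \qed

\begin{thebibliography}{99}
\bibitem{An63} A. Andreotti, \emph{Th\'eor\`emes de d\'ependance alg\'ebrique sur les espaces complexes pseudo-concaves}, Bull. Soc. Math. France 91 (1963).
\bibitem{AG62} A. Andreotti and H. Grauert, \emph{Th\'eor\`emes de finitude pour la cohomologie des espaces complexes}, Bull. Soc. Math. France 90 (1962).
\bibitem{Ba12} L. Baracco, \emph{The range of the tangential Cauchy--Riemann system on a CR embedded manifold}, Invent. Math. 190 (2012).
\bibitem{BT20} L. Baracco and A. Tumanov, \emph{A note on the closed range of $\db_b$ on $q$-convex manifolds}, arXiv:2004.08505.
\bibitem{BHPV} W. Barth, K. Hulek, C. Peters and A. Van de Ven, \emph{Compact complex surfaces}, 2nd ed., Springer, 2004.
\bibitem{BdM71} L. Boutet de Monvel, \emph{Boundary problems for pseudo-differential operators}, Acta Math. 126 (1971).
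\bibitem{BdM75} L. Boutet de Monvel, \emph{Int\'egration des \'equations de Cauchy--Riemann induites formelles}, S\'em. Goulaouic--Lions--Schwartz 1974--75, Exp. 9.
\bibitem{BS76} L. Boutet de Monvel and J. Sj\"ostrand, \emph{Sur la singularit\'e des noyaux de Bergman et de Szeg\H{o}}, Ast\'erisque 34--35 (1976).
\bibitem{Bu79} D. Burns, \emph{Global behavior of some tangential Cauchy--Riemann equations}, in: Partial differential equations and geometry, Dekker, 1979.
\bibitem{CP25} J. Cao and M. P\u{a}un, \emph{Remarks on relative canonical bundles and algebraicity criteria for foliations in K\"ahler context}, arXiv:2502.02183.
\bibitem{De92} J.-P. Demailly, \emph{Regularization of closed positive currents and intersection theory}, J. Algebraic Geom. 1 (1992).
\bibitem{De93} J.-P. Demailly, \emph{A numerical criterion for very ample line bundles}, J. Differential Geom. 37 (1993).
\bibitem{FK72} G. B. Folland and J. J. Kohn, \emph{The Neumann problem for the Cauchy--Riemann complex}, Ann. of Math. Studies 75, 1972.
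\bibitem{Ga77} P. Gauduchon, \emph{Le th\'eor\`eme de l'excentricit\'e nulle}, C. R. Acad. Sci. Paris 285 (1977).
\bibitem{HL75} F. R. Harvey and H. B. Lawson, \emph{On boundaries of complex analytic varieties I}, Ann. of Math. 102 (1975).
\bibitem{HN04} C. D. Hill and M. Nacinovich, \emph{Fields of CR meromorphic functions}, Rend. Sem. Mat. Univ. Padova 111 (2004).
\bibitem{Ho65} L. H\"ormander, \emph{$L^2$ estimates and existence theorems for the $\db$ operator}, Acta Math. 113 (1965).
\bibitem{Ho85} L. H\"ormander, \emph{The analysis of linear partial differential operators III}, Springer, 1985.
\bibitem{Hs10} C.-Y. Hsiao, \emph{Projections in several complex variables}, M\'em. Soc. Math. Fr. 123 (2010).
\bibitem{HM} C.-Y. Hsiao and G. Marinescu, \emph{On the singularities of the Szeg\H{o} projections on lower energy forms}, J. Differential Geom. 107 (2017). Numbering refers to the arXiv version.
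\bibitem{Ka79} Ma. Kato, \emph{Compact complex surfaces containing global strongly pseudoconvex hypersurfaces}, T\^ohoku Math. J. 31 (1979).
\bibitem{Ko85} J. J. Kohn, \emph{Estimates for $\db_b$ on pseudoconvex CR manifolds}, Proc. Sympos. Pure Math. 43 (1985).
\bibitem{Ko86} J. J. Kohn, \emph{The range of the tangential Cauchy--Riemann operator}, Duke Math. J. 53 (1986).
\bibitem{Le95} L. Lempert, \emph{Algebraic approximations in analytic geometry}, Invent. Math. 121 (1995).
\bibitem{OAI} OpenAI, \emph{Global spherical shells on minimal surfaces of class VII}, preprint, 2026, github.com/openai/math.
\bibitem{Ou25} W. Ou, \emph{A characterization of uniruled compact K\"ahler manifolds}, arXiv:2501.18088.
\bibitem{Sh85} M.-C. Shaw, \emph{$L^2$-estimates and existence theorems for the tangential Cauchy--Riemann complex}, Invent. Math. 82 (1985).
\bibitem{Ta87} C. H. Taubes, \emph{Gauge theory on asymptotically periodic $4$-manifolds}, J. Differential Geom. 25 (1987).
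\bibitem{Ya78} S.-T. Yau, \emph{On the Ricci curvature of a compact K\"ahler manifold and the complex Monge--Amp\`ere equation I}, Comm. Pure Appl. Math. 31 (1978).
\end{thebibliography}

\end{document}
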